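\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathbf e}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Regularity below density $\sqrt2$]{Mean curvature flow is regular below Gaussian density $\sqrt2$, uniformly in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a mean curvature flow of hypersurfaces with bounded entropy has bounded curvature at every point where one Gaussian density ratio is less than $\sqrt2$. The bound does not depend on the dimension, and the number $\sqrt2$ is optimal.
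\end{abstract}

\section{Introduction}

By a hypersurface we mean a smooth, properly embedded submanifold $\Sigma^n\subset\R^{n+1}$ without boundary. Its Gaussian areas are
\begin{gather*}
F_{y,s}(\Sigma)=(2\pi s)^{-\frac n2}\int_\Sigma e^{-\frac{|x-y|^2}{2s}},\qquad y\in\R^{n+1},\ s>0.
\end{gather*}
Their supremum $\lambda(\Sigma)$ is the entropy of Colding--Minicozzi \cite{CM}. We write $\lambda_r(\Sigma)\le\lambda(\Sigma)$ for the supremum over $s\le 2r^2$ only. For a mean curvature flow $\{M_t\}$ and a space-time point $X=(x_0,t_0)$, the Gaussian density ratio
\begin{gather*}
\Theta(X,r)=F_{x_0,2r^2}(M_{t_0-r^2})
\end{gather*}
is non-decreasing in $r$ by Huisken's monotonicity formula \cite{H}. Stone \cite{St} computed that the entropies $\Lambda_n=\lambda(\mathbb S^n)$ decrease strictly to $\sqrt2$.

The regularity theorems of Brakke \cite{B} and White \cite{W} (see also \cite{KT,DGS}) bound the curvature where the density ratios are below $1+\epsilon(n)$. It is natural to ask how large this threshold can be, and what the bound depends on. The first question is tied to the conjecture of Colding--Ilmanen--Minicozzi--White \cite{CIMW} that non-flat self-shrinkers have entropy at least $\Lambda_n$. Bernstein--Wang proved this for $n=2$ in \cite{BW3}, and they and Zhu proved the same bound for closed hypersurfaces \cite{BW2,Z}. For minimal cones, Ilmanen--White \cite{IW} obtained the density bound $\sqrt2$ in the topologically non-trivial area-minimizing case, and the recent preprint \cite{OAI} gives the sharp bound for all regular cones.

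Curvature and speed estimates at low entropy are also what drives the Hausdorff stability of round spheres, proved by Bernstein--Wang \cite{BW1} for $n=2$ and by S.~Wang \cite{Wa} for all $n$. Those estimates come from compactness arguments in a fixed dimension. So would any estimate deduced from a classification of self-shrinkers, and such arguments give no control of the constants as $n$ grows.

In this paper we determine the threshold below which the flow is regular uniformly in the dimension. Throughout, $|A|$ is the Hilbert--Schmidt norm of the second fundamental form.

\begin{thm}\label{main}
For any $\epsilon>0$ and $\Lambda\ge1$ there is $C=C(\epsilon,\Lambda)$, independent of $n$, with the following property. Let $\{M_t\}_{t\in[t_0-r^2,t_0]}$ be a smooth mean curvature flow of hypersurfaces in $\R^{n+1}$ with $\lambda_r(M_{t_0-r^2})\le\Lambda$, and let $X=(x_0,t_0)$ with $x_0\in M_{t_0}$. Then
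\begin{gather*}
\Theta(X,r)\le\sqrt2-\epsilon\qquad\Longrightarrow\qquad |A|(X)\le\frac Cr .
\end{gather*}
\end{thm}

The density is assumed small at only one point and one scale. As a consequence we get a dimension-free counterpart of the Hausdorff distance estimate of \cite[Lemma 6.1]{Wa}, and a dimension-free form of Allard's theorem \cite{A} for smooth minimal hypersurfaces.

\begin{cor}\label{cor1}
If $M_0\subset\R^{n+1}$ is a closed hypersurface with $\lambda_r(M_0)\le\sqrt2-\epsilon$, then its flow is smooth on $[0,r^2]$. There it satisfies
\begin{gather*}
|A|^2\le\frac{C(\epsilon)}t,\qquad \dist_H(M_{t_1},M_{t_2})\le C(\epsilon)\sqrt{n|t_2-t_1|}.
\end{gather*}
\end{cor}

\begin{cor}\label{cor2}
Let $M\subset\R^{n+1}$ be a minimal hypersurface with $\lambda(M)\le\Lambda$. If $x\in M$ and $\mathcal H^n(M\cap B_R(x))\le(\sqrt2-\epsilon)\omega_nR^n$, then $|A|(x)\le C(\epsilon,\Lambda)\sqrt n/R$.
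\end{cor}

The proof of Theorem \ref{main} has two parts. First, a flow with density ratio below $\sqrt2$ becomes nearly flat within a controlled number of scales. For this we use the Lorentz boosts of a signed distance function. That family was introduced in \cite{OAI} for minimal cones, following the min-max strategy of Marques--Neves \cite{MN} (see \cite{KZ} for the Gaussian setting). Here it is applied to slices of a flow, which satisfy no equation, and the error is controlled by the motion of the distance function.

Second, flatness at one point controls the curvature there. Covering arguments, Sobolev inequalities and compactness all cost a dependence on $n$, so we use the Ornstein--Uhlenbeck semigroup in their place. We state this step separately.

\begin{thm}\label{flat}
For any $\Lambda\ge1$ there are $\eta>0$ and $C$, independent of $n$, so that the following holds. Let $\{M_t\}$ and $X$ be as in Theorem \ref{main}, and assume $\Theta(X,r)\le\frac32$. If some affine hyperplane $P$ satisfies
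\begin{gather*}
b^2:=(4\pi r^2)^{-\frac n2}\int_{M_{t_0-r^2}}\frac{\dist(x,P)^2}{2r^2}\,e^{-\frac{|x-x_0|^2}{4r^2}}\le\eta^2,
\end{gather*}
then $|A|(X)\le Cb/r$.
\end{thm}

\begin{rem}
Theorem \ref{main} fails for $\epsilon=0$. On shrinking spheres, fix $y=r^2|A|^2(X)$ and let $n\to\infty$. Laplace's method gives $\Theta(X,r)^2\to\frac{1+2y}{1+y}<2$, and $y$ is arbitrary. This also shows $C(\epsilon,2)\ge c\,\epsilon^{-1/2}$ for small $\epsilon$.
\end{rem}

\begin{rem}
Our constant is effective, but far larger than $\epsilon^{-1/2}$. We do not treat higher codimension, nor entropy between $\sqrt2$ and $\Lambda_{n-1}$. Theorem \ref{main} uses the least-volume theorem of the preprint \cite{OAI}, quoted as Theorem \ref{SY} below. Theorem \ref{flat} does not.
\end{rem}

\section{Notations}

\subsection{}
Constants $C$ may depend on $\Lambda$ but never on $n$. We denote by $\gamma$ the standard Gaussian measure on $\R^{n+1}$, and set $\cL_0=\Delta_{\R^{n+1}}-x\cdot D$ and $T_t=e^{t\cL_0}$. We use the following standard facts about $T_t$.
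\begin{itemize}
\item It acts by $e^{-kt}$ on Hermite polynomials of degree $k$.
\item It is a contraction from $L^p(\gamma)$ to $L^q(\gamma)$ when $e^{2t}\ge\frac{q-1}{p-1}$ (Nelson \cite{N}).
\item If $|g|\le1$, then $|DT_tg|\le Ct^{-1/2}$ and $\|D^2T_tg\|_{op}\le Ct^{-1}$.
\item It multiplies bounds for $|Dg|$ and $\|D^2g\|_{op}$ by $e^{-t}$ and $e^{-2t}$.
\end{itemize}

Let $\Sigma$ be a hypersurface with unit normal $\nu$. We put $A=\nabla\nu$, $H=\tr A$ and
\begin{gather*}
\mu=(2\pi)^{-\frac n2}e^{-\frac{|x|^2}2}\mathcal H^n\lfloor\Sigma,\qquad F=\mu(\R^{n+1}),\qquad \phi=H-x\cdot\nu .
\end{gather*}
The operator $\cL=\Delta_\Sigma-x\cdot\nabla$ is symmetric in $L^2(\mu)$. For an ambient function $\psi$,
\begin{gather}\label{L}
\cL\psi=\cL_0\psi-D^2\psi(\nu,\nu)-\phi\,\nu\cdot D\psi .
\end{gather}
If $\e$ is a unit vector, $\e^\top$ is its part tangent to $\Sigma$. When $\psi$ is constant in the direction $\e$, we have
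\begin{gather}\label{tilt}
|\nu\cdot D\psi|\le|\e^\top||D\psi|,\qquad |D^2\psi(\nu,\nu)|\le|\e^\top|^2\|D^2\psi\|_{op}.
\end{gather}

\subsection{}
In the setting of Theorem \ref{main}, we normalize $X=(0,0)$ and $r^2=\frac12$, and put
\begin{gather*}
\Sigma_\tau=e^\tau M_{-e^{-2\tau}/2},\qquad\tau\ge0 .
\end{gather*}
We call $\{\Sigma_\tau\}$ a \emph{$\Lambda$-flow}, and $M_0$ its \emph{final slice}. Each $\Sigma_\tau$ moves with velocity $-\phi\nu$. By \cite{H} it has $F_{y,s}(\Sigma_\tau)\le\Lambda$ for all $y$ and all $s\le1$. The mass $F(\tau)$ of $\mu_\tau$ is non-increasing and at least $1$. Shifting $\tau$ by a positive constant gives another $\Lambda$-flow, and so does recentering at any point of the flow with $\tau>0$.

For ambient functions of polynomial growth, with derivatives of polynomial growth, a cut-off argument gives the weighted monotonicity formula (cf.\ \cite{Ec})
\begin{gather}\label{mono}
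\frac d{d\tau}\int\psi\,d\mu_\tau=\int\big[(\partial_\tau-\cL_0)\psi+D^2\psi(\nu,\nu)-\psi\phi^2\big]d\mu_\tau .
\end{gather}
In particular $F'=-\int\phi^2d\mu_\tau$. For $u=\e\cdot x-ae^\tau$ with $|\e|=1$ and $a\in\R$, formula \eqref{mono} and an integration by parts using \eqref{L} give
\begin{gather}
\frac d{d\tau}\int u^2d\mu_\tau=\int\big[2u^2-2|\e^\top|^2-u^2\phi^2\big]d\mu_\tau,\label{u2}\\
\frac d{d\tau}\int u\psi\,d\mu_\tau=\int u\big[\psi+(\partial_\tau+\cL_0)\psi-D^2\psi(\nu,\nu)-2\phi\,\nu\cdot D\psi-\psi\phi^2\big]d\mu_\tau .\label{upsi}
\end{gather}
The flatness of the flow is
\begin{gather*}
\beta(\tau)=\min_{|\e|=1,\ a\in\R}\|\e\cdot x-a\|_{L^2(\mu_\tau)} .
\end{gather*}
By \eqref{u2}, $\beta(\tau+t)\le e^t\beta(\tau)$ for $t\ge0$.

\subsection{}
The semigroup $T_t$ acts on measures through Mehler's kernel, which is symmetric with respect to $\gamma$. With $\theta=e^{-t}$, define
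\begin{gather*}
K_t(w\mu)(y):=\sqrt{1-\theta^2}\;T_t(w\mu)(y)=\big(2\pi(1-\theta^2)\big)^{-\frac n2}\int_\Sigma w(x)\,e^{-\frac{|x-\theta y|^2}{2(1-\theta^2)}} .
\end{gather*}
This is Huisken's kernel centered at the point $y$ at a rescaled time $t$ later. So the monotonicity formula gives
\begin{gather}\label{Kmono}
K_t\mu_\sigma\le K_{t+\sigma-\sigma'}\mu_{\sigma'}\le\Lambda\quad\text{on }\R^{n+1},\qquad 0\le\sigma'\le\sigma .
\end{gather}
Affine functions solve the heat equation on $M_t$, so their positive and negative parts are subsolutions. For $u$ as above this yields the mean value inequalities
\begin{gather}
u_\pm(y,\sigma+t)\le e^tK_t(u_\pm\mu_\sigma)(y),\qquad y\in\Sigma_{\sigma+t},\label{mv}\\
|\e\cdot z-a|\le\int|\e\cdot x-a|\,e^{x\cdot z-\frac{|z|^2}2}d\mu_0,\qquad z\in M_0 .\label{mv0}
\end{gather}

\section{Gaussian estimates for time slices}

In this section we transfer estimates from $\gamma$ to the flow. A \emph{slice} is one of the measures $\mu_\tau$ of a $\Lambda$-flow. The Gaussian measure of a hyperplane through $0$ is a slice.

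\begin{lem}\label{schur}
Let $\mu,\tilde\mu$ be slices and $1\le q<\infty$.
\begin{enumerate}
\item For $t\ge\frac1{100}$,
\begin{gather*}
\|T_t(w\mu)\|_{L^q(\gamma)}\le C\|w\|_{L^q(\mu)},\qquad \|T_tg\|_{L^q(\mu)}\le C\|g\|_{L^q(\gamma)}.
\end{gather*}
\item For $t>0$, $\|K_t(w\mu)\|_{L^q(\tilde\mu)}\le\Lambda\|w\|_{L^q(\mu)}$.
\item For $t\ge1$, $\|K_t(w\mu)\|_{L^4(\tilde\mu)}\le C\|w\|_{L^2(\mu)}$.
\item If $P$ is a polynomial of degree at most $k$, then $P$, $\cL_0P$, $|DP|$ and $|D^2P|$ have $L^q(\mu)$ norm at most $C(k,q,\Lambda)\|P\|_{L^2(\gamma)}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $t\ge\frac1{100}$ we have $T_t\mu\le C$ by \eqref{Kmono}. Jensen's inequality gives $|T_t(w\mu)|^q\le(T_t\mu)^{q-1}T_t(|w|^q\mu)$ and $|T_tg|^q\le T_t|g|^q$. Integrating and using the symmetry of the kernel proves (1). The same argument proves (2).

For (3), write $T_t=T_{1/5}T_{t-2/5}T_{1/5}$. Apply (1) to the outer factors and Nelson's theorem to the middle one, noting that $e^{6/5}>3$.

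For (4), write $P=T_1\tilde P$. All $L^q(\gamma)$ norms of polynomials of bounded degree are comparable, uniformly in $n$. So $\|\tilde P\|_{L^q(\gamma)}\le C\|P\|_{L^2(\gamma)}$, and (1) bounds $P$. Apply this bound to the polynomials $\cL_0P$, $|DP|^2$ and $|D^2P|^2$.
\end{proof}

The next lemma says that on a flat flow, most density ratios are not much larger than the one at the center. It plays the role of Allard's constancy lemma.

\begin{lem}\label{const}
Suppose a $\Lambda$-flow has $\|\e\cdot x\|_{L^2(\mu_0)}\le b\le1$. Then for all $\sigma\ge1$, all $t\ge\frac1{25}$ and every slice $\tilde\mu$,
\begin{gather*}
\int\big(K_t\mu_\sigma-F(0)\big)_+d\tilde\mu\le Cb .
\end{gather*}
\end{lem}

\begin{proof}
By \eqref{u2} there is $\sigma'\in[0,1]$ such that $\mu=\mu_{\sigma'}$ satisfies
\begin{gather*}
\int\big((\e\cdot x)^2+|\e^\top|^2\big)d\mu\le Cb^2,\qquad\int\phi^2d\mu\le C .
\end{gather*}
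By \eqref{Kmono} it suffices to bound $\int_Z(K_t\mu-F)\,d\tilde\mu$ for all $t\ge\frac1{25}$. Here $F=F(\sigma')\le F(0)$ and $Z=\{K_t\mu>F\}$.

Let $G=K_t(1_Z\tilde\mu)$. It is $T_{t/2}$ of a function bounded by $C$, so $|DG|+\|D^2G\|_{op}\le C$. Let $G'(x)=G(x-(\e\cdot x)\e)$. By \eqref{L} and \eqref{tilt},
\begin{gather*}
\Big|\frac d{ds}\int T_sG'\,d\mu\Big|=\Big|\int\cL_0T_sG'\,d\mu\Big|\le Ce^{-s}\int\big(|\e^\top|^2+|\phi||\e^\top|\big)d\mu\le Cbe^{-s}.
\end{gather*}
Integrate over $s\in(0,\infty)$ and use $|G-G'|\le C|\e\cdot x|$. This gives
\begin{gather*}
\int_ZK_t\mu\,d\tilde\mu=\int G\,d\mu\le F\int G'\,d\gamma+Cb .
\end{gather*}
Finally, let $\mu_P$ be the Gaussian measure of the hyperplane $\e^\perp$. Then $K_t\mu_P\le1$, so $\int G'd\gamma=\int_ZK_t\mu_P\,d\tilde\mu\le\tilde\mu(Z)$.
\end{proof}

The last lemma is an instance of Stein's method \cite{Ste}.

\begin{lem}\label{stein}
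If $\mu$ is a slice and $g$ is $1$-Lipschitz on $\R^{n+1}$, then
\begin{gather*}
\Big|\int g\,d\mu-F\int g\,d\gamma\Big|\le F+\|\phi\|_{L^1(\mu)} .
\end{gather*}
\end{lem}

\begin{proof}
We have $|DT_sg|\le e^{-s}$ and $\|D^2T_sg\|_{op}\le e^{-2s}(1-e^{-2s})^{-1/2}$. Both bounds have integral $1$ over $(0,\infty)$. By \eqref{L},
\begin{gather*}
\frac d{ds}\int T_sg\,d\mu=\int\big[D^2T_sg(\nu,\nu)+\phi\,\nu\cdot DT_sg\big]d\mu .
\end{gather*}
Now integrate in $s$.
\end{proof}

\section{Improvement of flatness and proof of Theorem \ref{flat}}

We first show that flatness improves on any interval where little mass is lost. Treating the positive and negative parts of the height function by the monotonicity formula is close in spirit to \cite{DGS}.

\begin{lem}\label{decay}
There are $L\ge1$ and $\delta>0$, depending only on $\Lambda$, so that the following holds. If a $\Lambda$-flow has $F(0)\le\frac74$, $F(0)-F(L)\le\delta$ and $\beta(0)\le\delta$, then $\beta(L)\le e^{-9L/10}\beta(0)$.
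\end{lem}

\begin{proof}
Let $s=\frac1{25}$ and $L\in1+s\mathbb N$. We write $C_L$ for constants that also depend on $L$. We write $o(1)$ for quantities that tend to $0$ with $\delta$, at a rate depending only on $\Lambda$ and $L$.

We may assume $\beta(0)>0$. Let $(\e,a)$ attain $\beta(0)$, and put
\begin{gather*}
U=\frac{\e\cdot x-ae^\tau}{\beta(0)},\qquad N(\tau)=\|U\|_{L^2(\mu_\tau)} .
\end{gather*}
By minimality, $U$ is orthogonal in $L^2(\mu_0)$ to all affine functions that are constant in the direction $\e$. By \eqref{mv0} with $z=0$, we have $|a|\le2\beta(0)$. So \eqref{u2} gives, on $[0,L]$,
\begin{gather}\label{apriori}
\begin{gathered}
N(\tau)\le e^\tau,\qquad\int_0^L\!\!\int U^2\phi^2\le C_L,\\
\|\e\cdot x\|_{L^2(\mu_\tau)}=o(1),\qquad\int_0^L\!\!\int\big(|\e^\top|^2+\phi^2\big)=o(1).
\end{gathered}
\end{gather}
Fix $\sigma\in[1,L-s]$. By \eqref{mv} and Lemma \ref{schur}(3), $\|U\|_{L^4(\mu_\sigma)}\le C_L$.

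\begin{claim}\label{cl}
$\|K_s(U\mu_\sigma)\|_{L^2(\mu_{\sigma+s})}\le Ce^{-\sigma}+o(1)$.
\end{claim}

\begin{proof}(of Claim \ref{cl})
Let $w=T_{s/4}(U\mu_\sigma)$, so that $\|w\|_{L^2(\gamma)}\le C_L$. For $g\in L^2(\gamma)$ put $G=T_{s/4}g$ and $G'(x)=G(x-(\e\cdot x)\e)$. Consider the linear functional
\begin{gather*}
I(g)=e^\sigma\int U\,T_\sigma G'\,d\mu_0 .
\end{gather*}
Lemma \ref{schur}(1) for the hyperplane $\e^\perp$ gives $\|G'\|_{L^2(\gamma)}\le C\|g\|_{L^2(\gamma)}$. The Hermite components of $G'$ of degree $0$ and $1$ do not contribute to $I(g)$, by the orthogonality of $U$. On the other components $T_{\sigma-1}$ has norm at most $e^{-2(\sigma-1)}$. Applying Lemma \ref{schur}(1) to the remaining factor $T_1$, we get
\begin{gather*}
I(g)=\int w_1g\,d\gamma\qquad\text{for some $w_1$ with}\qquad\|w_1\|_{L^2(\gamma)}\le Ce^{-\sigma}.
\end{gather*}

Now suppose $|g|\le1$. Then $\psi=T_{\sigma-\tau}G'$ solves $(\partial_\tau+\cL_0)\psi=0$, is constant in the direction $\e$, and has $|\psi|+|D\psi|+\|D^2\psi\|_{op}\le C$. Also $\int wg\,d\gamma=\int UG\,d\mu_\sigma$. So \eqref{upsi} and \eqref{tilt} give
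\begin{gather*}
\Big|\int wg\,d\gamma-I(g)\Big|\le C\int|U||\e\cdot x|\,d\mu_\sigma+C_L\int_0^\sigma\!\!\int|U|\big(|\e^\top|^2+|\phi|+\phi^2\big).
\end{gather*}
The right side is $o(1)$ by \eqref{apriori} and the Cauchy--Schwarz inequality.

Thus $w-w_1$ is $o(1)$ in $L^1(\gamma)$ and bounded by $C_L$ in $L^2(\gamma)$. By interpolation it is $o(1)$ in $L^p(\gamma)$ for $p=1+e^{-s/2}<2$. Nelson's theorem gives $\|T_{s/4}w\|_{L^2(\gamma)}\le Ce^{-\sigma}+o(1)$. Since $T_s(U\mu_\sigma)=T_{s/2}T_{s/4}w$, the claim follows from Lemma \ref{schur}(1).
\end{proof}

By Lemma \ref{const}, the bounded function $(K_s\mu_\sigma-\frac74)_+$ is $o(1)$ in $L^2(\mu_{\sigma+s})$. Likewise $(K_s\mu_{\sigma+s}-\frac74)_+$ is $o(1)$ in $L^2(\mu_\sigma)$. Using the $L^4$ bound for $U$ and Lemma \ref{schur}(2), we find
\begin{align*}
\int K_s(|U|\mu_\sigma)^2d\mu_{\sigma+s}&\le\int K_s\mu_\sigma\cdot K_s(U^2\mu_\sigma)\,d\mu_{\sigma+s}\\
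&\le\tfrac74\int U^2\,K_s\mu_{\sigma+s}\,d\mu_\sigma+o(1)\le\big(\tfrac74\big)^2N(\sigma)^2+o(1).
\end{align*}
On $\Sigma_{\sigma+s}$, inequality \eqref{mv} gives
\begin{gather*}
|U|\le e^s\max_\pm K_s(U_\pm\mu_\sigma)=\frac{e^s}2\Big(K_s(|U|\mu_\sigma)+|K_s(U\mu_\sigma)|\Big).
\end{gather*}
Since $\frac78e^s\le e^{-2s}$, Claim \ref{cl} now yields
\begin{gather*}
N(\sigma+s)\le e^{-2s}N(\sigma)+Ce^{-\sigma}+o(1).
\end{gather*}
Iterating from $N(1)\le e$, we obtain $N(L)\le Ce^{-L}+o(1)$ with $C$ independent of $L$. Choose $L$ large and then $\delta$ small, so that $N(L)\le e^{-9L/10}$.
\end{proof}

\begin{lem}\label{scales}
There is $\eta_1(\Lambda)>0$ so that the following holds. Suppose a $\Lambda$-flow has $F(0)\le\frac74$ and $\|\e\cdot x-a\|_{L^2(\mu_0)}\le b\le\eta_1$. Then one of the two unit normals $\nu_0$ of the final slice at $0$ satisfies
\begin{gather*}
|\nu_0-\e|\le Cb,\qquad\|\nu_0\cdot x\|_{L^2(\mu_\tau)}\le Cb\,e^{-9\tau/10}\quad\text{for all }\tau\ge0 .
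\end{gather*}
\end{lem}

\begin{proof}
The mass drops by more than $\delta$ on at most $1/\delta$ of the intervals $[jL,(j+1)L]$. On each of those, $\beta$ grows by a factor of at most $e^L$. If $\eta_1=\delta e^{-L/\delta}$, then by induction Lemma \ref{decay} applies on all the others. Hence $\beta(\tau)\le Cb\,e^{-9\tau/10}$.

Put $b_j=be^{-9j/10}$ and $(\e_0,a_0)=(\e,a)$. For integers $j\ge1$, let $(\e_j,a_j)$ attain $\beta(j)$. Then $|a_j|\le Cb_j$ by \eqref{mv0}. By \eqref{u2},
\begin{gather*}
\int_{j+1}^{j+2}\!\!\int\big(|\e_j^\top|^2+|\e_{j+1}^\top|^2\big)\le Cb_j^2 .
\end{gather*}
As $F\ge1$, there is a point where both $\e_j$ and $\e_{j+1}$ are within $Cb_j$ of $\pm\nu$. So we can choose signs with $|\e_{j+1}-\e_j|\le Cb_j$.

The limit $\nu_0$ of the $\e_j$ has $|\nu_0-\e_j|\le Cb_j$. By Lemma \ref{schur}(4), $\|\nu_0\cdot x\|_{L^2(\mu_j)}\le Cb_j$, and \eqref{u2} covers the times in between. Since $\Sigma_\tau$ converges to the tangent plane of the final slice, $\nu_0$ is its normal.
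\end{proof}

Next we apply this at most points of the flow in order to bound the mass.

\begin{lem}\label{mass}
If a $\Lambda$-flow has $F(0)\le\frac32$ and $\|\e\cdot x\|_{L^2(\mu_0)}\le b\le1$, then $F(3)\le1+Cb$.
\end{lem}

\begin{proof}
By \eqref{u2}, choose $\sigma\in[2,3]$ with $\int|\e^\top|^2d\mu_\sigma\le Cb^2$. Let $\theta=e^{1-\sigma}$. For $y\in\Sigma_\sigma$, recenter the flow at $y$, starting from $\Sigma_1$. The new $\Lambda$-flow has first slice $(\Sigma_1-\theta y)/\sqrt{1-\theta^2}$ and final slice $\theta(\Sigma_\sigma-y)/\sqrt{1-\theta^2}$. Its initial mass is $K_{\sigma-1}\mu_1(y)$. The $L^2$ distance $b_y$ of its first slice to the image of the hyperplane $\e^\perp$ is given by
\begin{gather*}
b_y^2=(1-\theta^2)^{-1}K_{\sigma-1}\big((\e\cdot x)^2\mu_1\big)(y).
\end{gather*}
For a small $\eta_2(\Lambda)\le\eta_1$, let
\begin{gather*}
Y=\{y\in\Sigma_\sigma:\ b_y\le\eta_2,\ K_{\sigma-1}\mu_1(y)\le\tfrac74\}.
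\end{gather*}
Lemmas \ref{schur}(2) and \ref{const} give $\mu_\sigma(\Sigma_\sigma\setminus Y)\le Cb$.

We claim that the projection to $\e^\perp$ is injective on $Y$. By \eqref{mv0} with $z=0$, every $y\in Y$ has $|\e\cdot y|\le C\eta_2$. Suppose two points of $Y$ differ by a multiple of $\e$. Then the final slice of the flow recentered at one of them contains a point $h\e$ with $0<|h|\le C\eta_2\le1$.

Let $\nu_0$ be given by Lemma \ref{scales} for this flow. Shift the flow by $\tau=-\log|h|$, so that its final slice contains $\pm\e$. Now apply \eqref{mv0} to the function $\nu_0\cdot x$ with $z=\pm\e$. Since $\int e^{\pm2\e\cdot x}d\mu\le e^2\Lambda$ on every slice, we get $|\nu_0\cdot\e|\le C\eta_2$. For small $\eta_2$ this contradicts $|\nu_0-\e|\le C\eta_2$.

The area formula now gives $\int_Y|\nu\cdot\e|\,d\mu_\sigma\le1$. Since $1-|\nu\cdot\e|\le|\e^\top|^2$, we conclude that $F(3)\le F(\sigma)\le1+Cb$.
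\end{proof}

\begin{proof}(of Theorem \ref{flat})
Pass to the $\Lambda$-flow. Let $\e=\nu_0$ be given by Lemma \ref{scales}, and put $u=\e\cdot x$ and $b_\tau=be^{-9\tau/10}$. Let $\tau\ge3$ and $J=[\tau,\tau+1]$. For $\eta$ small, Lemmas \ref{scales} and \ref{mass} and formula \eqref{u2} give
\begin{gather*}
\sup_J\int u^2+\int_J\!\int\big(|\e^\top|^2+u^2\phi^2\big)\le Cb_\tau^2,\qquad\int_J\!\int\phi^2\le F(\tau)-1\le Cb_\tau .
\end{gather*}

Let $B$ be a symmetric matrix with $B\e=0$ and $|B|=1$. Put $\psi=x\cdot Bx-\tr B$, so that $\cL_0\psi=-2\psi$. Apply \eqref{mono} to the polynomial $\psi^4+|D\psi|^4$. With Lemma \ref{schur}(4), this gives $\int_J\int(\psi^4+|D\psi|^4)\phi^2\le C$. Hence, by Cauchy--Schwarz,
\begin{gather*}
\int_J\!\int\big(\psi^2+|D\psi|^2\big)\phi^2\le Cb_\tau^{1/2}.
\end{gather*}
Let $m(\tau)=\int u\psi\,d\mu_\tau$. By \eqref{upsi} and \eqref{tilt},
\begin{gather*}
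\int_J|m'+m|\le\int_J\!\int|u|\big(2|\e^\top|^2+2|\phi||D\psi|+|\psi|\phi^2\big)\le Cb_\tau^{5/4}=Cb^{5/4}e^{-9\tau/8}.
\end{gather*}
Since $\frac98>1$ and $|m(3)|\le Cb$, summing over unit intervals shows that $|e^\tau m(\tau)|\le Cb$ for all $\tau\ge3$.

Near $X$, the flow $M_t$ is the graph over $\e^\perp$ of a function
\begin{gather*}
\tfrac12x\cdot A_0x+t\tr A_0+O\big((|x|^2+|t|)^{3/2}\big),\qquad A_0=\pm A(X).
\end{gather*}
The rest of the flow contributes a super-exponentially small amount to $m(\tau)$. Therefore
\begin{gather*}
\lim_{\tau\to\infty}e^\tau m(\tau)=\frac12\int(x\cdot A_0x-\tr A_0)(x\cdot Bx-\tr B)\,d\gamma=\tr(A_0B).
\end{gather*}
Taking the supremum over $B$ gives $|A|(X)\le Cb$.
\end{proof}

\section{A sharp inequality for families of Lipschitz functions}

This section is where the number $\sqrt2$ enters. We start from the following result.

\begin{thm}\label{SY}
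(\cite[Theorem 1.1]{OAI}) Let $l\ge2$. A closed connected minimal hypersurface of $\mathbb S^{l+1}$ that is not totally geodesic has volume at least that of the smallest of the products $\mathbb S^p(\sqrt{p/l})\times\mathbb S^q(\sqrt{q/l})$ with $p,q\ge1$ and $p+q=l$.
\end{thm}

The volume of such a product is $|\mathbb S^l|\Lambda_p\Lambda_q/\Lambda_l$, which exceeds $\sqrt2|\mathbb S^l|$.

\begin{cor}\label{gap}
No stationary integral $m$-varifold in $\mathbb S^{m+1}$ has mass strictly between $|\mathbb S^m|$ and $\sqrt2|\mathbb S^m|$.
\end{cor}

\begin{proof}
The cone over such a varifold is singular, and all its densities are below $\sqrt2$. Dimension reduction \cite{S} produces a non-flat stationary cone of codimension one, smooth away from its vertex, with multiplicity one and density below $\sqrt2$. It is not one-dimensional, since then it would have at least three rays and density at least $\frac32$. So its link is a smooth closed minimal hypersurface of some $\mathbb S^{l+1}$. Each component has volume at least $|\mathbb S^l|$, so the link is connected. It is not totally geodesic, so $l\ge2$. This contradicts Theorem \ref{SY}.
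\end{proof}

\begin{prop}\label{width}
Let $u_v$, for $v\in\bar B_1\subset\R^{n+1}$, be $1$-Lipschitz functions on $\R^{n+1}$ that depend continuously on $v$ in $C^0_{loc}$. Suppose $u_v(x)=-v\cdot x$ when $|v|=1$. Then for every $\rho>0$,
\begin{gather*}
W:=\sup_{v\in\bar B_1,\ c\in\R}\ \frac1\rho\int e^{-\frac{(u_v-c)^2}{2\rho^2}}d\gamma\ \ge\ \sqrt{\frac2{1+2\rho^2}} .
\end{gather*}
\end{prop}

\begin{proof}
Put $Q=\sqrt{1+2\rho^2}$ and suppose $QW<\sqrt2$. We transplant the family to a sphere of large dimension and run the Allen--Cahn flow.

Let $N=n+1+2j$. Let $S$ be the sphere of radius $\sqrt N$ in $\R^{n+1}\times\R^j\times\R^j$, with coordinates $(x,z,z')$. Let $\mathcal A$ be the area of its equator, so that $|S|/\mathcal A\to\sqrt{2\pi}$ as $j\to\infty$. Define
\begin{gather*}
\xi=|z|-|z'|,\qquad w_{v,c}=u_v(x)-c-\rho\,\xi .
\end{gather*}
These functions are $Q$-Lipschitz. Under the uniform probability measure on $S$, the pair $(x,\xi)$ has a density $p_j$ proportional to
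\begin{gather*}
(N-|x|^2-\xi^2)_+^{j-1}\,(2N-2|x|^2-\xi^2)^{-1/2}.
\end{gather*}
As $j\to\infty$ with $n$ fixed, $p_j$ converges locally uniformly to the standard Gaussian density. It is also dominated by a fixed multiple of $e^{-(|x|^2+\xi^2)/4}$. The density of $w_{v,c}$ at a value $t$ is $\rho^{-1}\int p_j\big(x,(u_v-c-t)/\rho\big)dx$. So it is at most $W/\sqrt{2\pi}+o(1)$, uniformly in $v$, $c$ and $t$.

For $\alpha>0$, consider the Allen--Cahn energy and the initial data
\begin{gather*}
E_\alpha(f)=\frac34\int_S\Big(\frac\alpha2|\nabla f|^2+\frac{(1-f^2)^2}{2\alpha}\Big),\qquad f_{v,c}=\tanh\frac{w_{v,c}}{\alpha Q}.
\end{gather*}
The integrand of $E_\alpha(f_{v,c})$ is at most $\alpha^{-1}\mathrm{sech}^4(w_{v,c}/\alpha Q)$, and $\frac34\int_\R\mathrm{sech}^4=1$. We can therefore fix $j$ and $\Gamma<\sqrt2$ so that $E_\alpha(f_{v,c})\le\Gamma\mathcal A$ for all $\alpha$, $v$ and $c$.

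Call $f:S\to[-1,1]$ \emph{balanced} if it is orthogonal to all affine functions on $\R^N$. Let $e_\alpha$ be the infimum of $E_\alpha$ over balanced functions. Then
\begin{gather}\label{bal}
\liminf_{\alpha\to0}e_\alpha>\mathcal A .
\end{gather}
Otherwise the Modica--Mortola theorem \cite{Mo} gives a set of half volume, with zero centroid and perimeter at most $\mathcal A$. By the spherical isoperimetric inequality this set is a hemisphere, but the centroid of a hemisphere is not zero.

Let $f_{v,c}(t)$ be the gradient flow of $E_\alpha$ starting from $f_{v,c}$. It depends continuously on $(v,c)$ and stays invariant under $O(j)\times O(j)$. Choose $c_0$ so large that $\mp w_{v,\pm c_0}>0$ on $S$ for all $v$. By the maximum principle, $\mp\int_Sf_{v,\pm c_0}(t)>0$ for all $t$.

For $|v|=1$, let $R_v$ be the reflection across $\{v\cdot x=0\}$. The inequality $f_{v,c}<f_{v,c}\circ R_v$ holds on $\{v\cdot x>0\}$ at $t=0$, and the maximum principle preserves it. So $\int_S(v\cdot x)f_{v,c}(t)<0$.

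By Brouwer's theorem, the map
\begin{gather*}
(v,c)\mapsto\Big(\int_Sx\,f_{v,c}(t),\ \int_Sf_{v,c}(t)\Big)
\end{gather*}
has a zero in $\bar B_1\times[-c_0,c_0]$ for each $t$. At this zero $f_{v,c}(t)$ is balanced, by its symmetry in $z$ and $z'$. Let $t\to\infty$ and take a limit of these parameters. We obtain a trajectory whose energy never falls below $e_\alpha$. It subconverges to a critical point of $E_\alpha$ with energy in $[e_\alpha,\Gamma\mathcal A]$.

By Hutchinson--Tonegawa \cite{HT} (see \cite{Gu} for closed manifolds), the energy measures of critical points with $|f|\le1$ and bounded energy subconverge, as $\alpha\to0$, to a stationary integral varifold. By \eqref{bal} its mass lies in $(\mathcal A,\Gamma\mathcal A]$. This contradicts Corollary \ref{gap}.
\end{proof}

\section{Lorentz boosts of the distance function}

\subsection{}
Let $\Sigma$ be a slice of a $\Lambda$-flow. It separates $\R^{n+1}$, so it has a signed distance function $d$, and we take $\nu=Dd$ on $\Sigma$. Let $\pi$ be the nearest point projection, which is defined almost everywhere. We measure the failure of $\Sigma$ to be a self-shrinker by
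\begin{gather*}
\cD=\int|\phi\circ\pi|\,d\gamma .
\end{gather*}

For $y\in\Sigma$, the numbers $s$ with $d(y+s\nu)=s$ form an interval containing $0$. On it $1+s\kappa_i\ge0$, where the $\kappa_i$ are the principal curvatures. Define
\begin{gather*}
J(y,s)=e^{-s\,y\cdot\nu}\prod_{i=1}^n(1+s\kappa_i)
\end{gather*}
on this interval, and $J=0$ outside it. By the area formula,
\begin{gather}\label{normal}
\int g\,d\gamma=\frac1{\sqrt{2\pi}}\int_\Sigma\int_\R g(y+s\nu)\,J(y,s)\,e^{-\frac{s^2}2}\,ds\,d\mu(y).
\end{gather}
As in Heintze--Karcher \cite{HK}, the derivative $\partial_s\log J=\sum\frac{\kappa_i}{1+s\kappa_i}-y\cdot\nu$ is non-increasing in $s$ and equals $\phi$ at $s=0$. Hence
\begin{gather}\label{HK}
J(y,s)\le1\ \text{ if }s\phi\le0,\qquad J(y,s)\le1+|\phi|\int_{-S}^SJ(y,s')\,ds'\ \text{ if }|s|\le S .
\end{gather}

\subsection{}
Give $\R^{n+1}\times\R$ the Minkowski form $|x|^2-t^2$. For $v=|v|\e$ with $|v|<1$, put $\ell=(1-|v|^2)^{-1/2}$. The boost $\mathcal B_v$ fixes $\e^\perp\times\{0\}$ and acts by
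\begin{gather*}
t'=\ell(t-v\cdot x),\qquad\e\cdot x'=\ell(\e\cdot x-|v|t).
\end{gather*}
An entire $1$-Lipschitz graph contains no timelike pair of points, and it meets every timelike line exactly once. So $\mathcal B_v$ maps the graph of $d$ to the graph of a $1$-Lipschitz function $d_v$ on $\R^{n+1}$, and $d_v$ depends continuously on $v$. The point $(x,d_v(x))$ is the image of a point with time coordinate $\ell(d_v(x)+v\cdot x)$.

\begin{lem}\label{boost}
For $|v|<1$, $S>0$ and any Borel function $\chi:\R\to[0,1]$,
\begin{gather*}
\int\chi(d_v)\,d\gamma\le\gamma\big\{\ell|d_v+v\cdot x|>S\big\}+\Big(\frac F{\sqrt{2\pi}}+e^{\frac{S^2}2}\cD\Big)\int_\R\chi .
\end{gather*}
\end{lem}

\begin{proof}
The graph of $d$ consists of the points $(y,0)+sk$, where $y\in\Sigma$, $k=(\nu,1)$ and $d(y+s\nu)=s$. Given $(y,c)\in\Sigma\times\R$, there is a unique $s=s(y,c)$ for which $\mathcal B_v((y,0)+sk)$ has time coordinate $c$. Write this point as $(x(y,c),c)$.

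The vector $k$ is null, and it is orthogonal to $T_y\Sigma\times\{0\}$. Write $\mathcal B_vk$ as a multiple of $(\nu',1)$, where $|\nu'|=1$. Then $\partial_cx=\nu'$. For $w\in T_y\Sigma$,
\begin{gather*}
(\partial_wx,0)=\mathcal B_v\big[((I+sA)w,0)+(\partial_ws)k\big].
\end{gather*}
Since $\mathcal B_v$ preserves the Minkowski form, $\partial_wx\perp\nu'$ and $|\partial_wx|=|(I+sA)w|$. So the map $(y,c)\mapsto x$ has Jacobian $\prod|1+s\kappa_i|$. For the same reason,
\begin{gather*}
|x|^2=|y|^2+2s\,y\cdot\nu+c^2 .
\end{gather*}
The area formula gives
\begin{gather*}
\int_{\{\ell|d_v+v\cdot x|\le S\}}\chi(d_v)\,d\gamma\le\frac1{\sqrt{2\pi}}\int_\R\chi(c)e^{-\frac{c^2}2}\int_{\{|s(y,c)|\le S\}}J(y,s(y,c))\,d\mu(y)\,dc .
\end{gather*}
By \eqref{HK} and \eqref{normal}, the inner integral is at most $F+\sqrt{2\pi}\,e^{S^2/2}\cD$.
\end{proof}

For $\kappa\in(0,1)$, we call $\Sigma$ \emph{$\kappa$-spread} if $\mu\{\e\cdot x\ge\kappa\}\ge\kappa$ for every unit vector $\e$.

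\begin{lem}\label{bdry}
Suppose $\Sigma$ is $\kappa$-spread, $F\le2$ and $\|\phi\|_{L^1(\mu)}\le1$. Then for $v=|v|\e$ with $|v|<1$,
\begin{gather*}
\int|d_v+v\cdot x|\,d\gamma\le\frac{C\ell}\kappa .
\end{gather*}
If also $|v|\ge\frac12$, then
\begin{gather*}
\int\min\big(|d_v+\e\cdot x|,1\big)\,d\gamma\le\frac C{\ell\kappa^3}.
\end{gather*}
\end{lem}

\begin{proof}
Let $r_\pm$ be the distance to $\Sigma\cap\{\pm\e\cdot x\ge\kappa\}$. Apply Lemma \ref{stein} to $(6/\kappa-r_\pm)_+$. It gives $\gamma\{r_\pm\le6/\kappa\}\ge\kappa/4$. The Gaussian Poincar\'e inequality gives $\mathrm{Var}_\gamma(r_\pm)\le1$. So
\begin{gather*}
\omega:=r_++r_-+|\e\cdot x|\qquad\text{satisfies}\qquad\|\omega\|_{L^2(\gamma)}\le C/\kappa .
\end{gather*}

Fix $x$ and put $\alpha=d_v(x)+v\cdot x$. The preimage of $(x,d_v(x))$ under $\mathcal B_v$ has time coordinate $\ell\alpha$. Its $\e$-coordinate is $\e\cdot x/\ell+|v|\ell\alpha$, and its $\e^\perp$-component $x_\perp$ is that of $x$. It lies on the graph of $d$, so $\ell|\alpha|$ is at most its distance to any $y\in\Sigma$. With $m=\e\cdot y-\e\cdot x/\ell$, this says
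\begin{gather*}
\alpha^2+2|v|\ell\,\alpha m\le|x_\perp-y_\perp|^2+m^2 .
\end{gather*}
Choose $y$ attaining $r_+(x)$ if $\alpha\ge0$, and attaining $r_-(x)$ otherwise. The right side is then at most $\omega(x)^2$. In particular $|m|\le\omega$, so $|\alpha|\le3\ell\omega$. This proves the first inequality.

If $|\e\cdot x|\le\ell\kappa/2$, then $\alpha m\ge|\alpha|\kappa/2$, and so $|\alpha|\le\omega^2/(|v|\ell\kappa)$. The remaining $x$ have Gaussian measure at most $2/(\ell\kappa)$. Since $|v-\e|\le\ell^{-2}$, the second inequality follows.
\end{proof}

\begin{prop}\label{static}
For any $\epsilon,\kappa\in(0,\frac14)$ there is $\delta(\epsilon,\kappa)>0$, independent of $n$, so that the following holds. If $\Sigma$ is $\kappa$-spread and $\cD+\|\phi\|_{L^1(\mu)}\le\delta$, then $F>\sqrt2-\epsilon$.
\end{prop}

\begin{proof}
We may assume $F\le2$ and $\delta\le1$. Choose $\rho\in(0,1)$ with $\sqrt{2/(1+2\rho^2)}\ge\sqrt2-\epsilon/2$. Let $\chi_c(t)=e^{-(t-c)^2/2\rho^2}$. Then $\int_\R\chi_c=\sqrt{2\pi}\rho$ and $|\chi_c(t)-\chi_c(t')|\le\rho^{-1}\min(|t-t'|,1)$.

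By Lemma \ref{bdry}, there is $b_0=b_0(\epsilon,\kappa)<1$ such that, for all unit vectors $\e$,
\begin{gather*}
\int\min\big(|d_{b_0\e}+\e\cdot x|,1\big)\,d\gamma\le\frac{\rho^2}{10}.
\end{gather*}
For $v=|v|\e\in\bar B_1$, define
\begin{gather*}
u_v=\begin{cases}d_{2b_0v},&|v|\le\frac12,\\ (2-2|v|)\,d_{b_0\e}-(2|v|-1)\,\e\cdot x,&|v|\ge\frac12 .\end{cases}
\end{gather*}
This family satisfies the hypotheses of Proposition \ref{width}. For $|v|\ge\frac12$,
\begin{gather*}
\frac1\rho\int\chi_c(u_v)\,d\gamma\le\frac1\rho\int\chi_c(-\e\cdot x)\,d\gamma+\frac1{10}\le\frac{11}{10}<\sqrt2-\frac\epsilon2 .
\end{gather*}
For $|v|\le\frac12$, Lemmas \ref{boost} and \ref{bdry} and Markov's inequality give
\begin{gather*}
\frac1\rho\int\chi_c(u_v)\,d\gamma\le F+\frac C{(1-b_0^2)\kappa\rho S}+\sqrt{2\pi}\,e^{\frac{S^2}2}\delta .
\end{gather*}
Choose $S$ large and then $\delta$ small, so that the last two terms add up to less than $\epsilon/2$. Proposition \ref{width} now gives $F>\sqrt2-\epsilon$.
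\end{proof}

\section{Proof of Theorem \ref{main}}

It remains to find a time at which $\cD$ is small. The idea is that the distance to the flow can decrease only slowly, while its Gaussian average stays bounded.

\begin{lem}\label{time}
If a $\Lambda$-flow has $F(0)\le\sqrt2$ and $L\ge1$, then there is $\tau\in[0,L+1]$ with
\begin{gather*}
\cD(\tau)+\|\phi\|_{L^1(\mu_\tau)}\le\frac5{\sqrt L}.
\end{gather*}
\end{lem}

\begin{proof}
The signed distance $d(x,\tau)$ is locally Lipschitz, and $\partial_\tau d=\phi\circ\pi$ almost everywhere. By \eqref{normal} and the first inequality in \eqref{HK},
\begin{gather*}
\int\big(\partial_\tau|d|\big)_-\,d\gamma\le\frac12\|\phi\|_{L^1(\mu_\tau)} .
\end{gather*}
Since $\cD=\int\big|\partial_\tau|d|\big|\,d\gamma$, it follows that for every $\tau_1>0$,
\begin{gather*}
\int_0^{\tau_1}\cD\,d\tau\le\int|d(\cdot,\tau_1)|\,d\gamma+\int_0^{\tau_1}\|\phi\|_{L^1(\mu_\tau)}\,d\tau .
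\end{gather*}

We have $\int_0^\infty\int\phi^2\le\sqrt2-1$ and $F\le\sqrt2$. Hence $\int_0^\infty\|\phi\|_{L^1(\mu_\tau)}^2d\tau\le1$. Choose $\tau_1\in[L,L+1]$ with $\|\phi\|_{L^1(\mu_{\tau_1})}\le1$. Lemma \ref{stein} with $g=|d|$ gives $\int|d(\cdot,\tau_1)|\,d\gamma\le2$. Therefore
\begin{gather*}
\int_0^{\tau_1}\big(\cD+\|\phi\|_{L^1(\mu_\tau)}\big)d\tau\le2+2\sqrt{L+1}\le5\sqrt L ,
\end{gather*}
and the lemma follows because $\tau_1\ge L$.
\end{proof}

\begin{proof}(of Theorem \ref{main})
We may assume $\epsilon<\frac14$. Pass to the $\Lambda$-flow, which has $F(0)\le\sqrt2-\epsilon$. Let $\eta$ be the constant of Theorem \ref{flat}. Let $\tau$ be given by Lemma \ref{time}, for a large $L=L(\epsilon,\Lambda)$ chosen below.

\begin{claim}\label{cl2}
If $L$ is large enough, then $\beta(\tau)\le\eta$.
\end{claim}

\begin{proof}(of Claim \ref{cl2})
Suppose not, and let $\e$ be any unit vector. Then $\int(\e\cdot x)^2d\mu_\tau\ge\eta^2$. Also $\int(\e\cdot x)^4d\mu_\tau\le C$ by Lemma \ref{schur}(4). H\"older's inequality gives $\int|\e\cdot x|\,d\mu_\tau\ge\eta^3/C$. On the other hand, by \eqref{L},
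\begin{gather*}
\Big|\int\e\cdot x\,d\mu_\tau\Big|\le\|\phi\|_{L^1(\mu_\tau)}\le\frac5{\sqrt L}.
\end{gather*}
So for large $L$ and any $\kappa>0$,
\begin{gather*}
\frac{\eta^3}{4C}\le\int(\e\cdot x)_+\,d\mu_\tau\le2\kappa+C'\mu_\tau\{\e\cdot x\ge\kappa\}^{1/2}.
\end{gather*}
Thus $\Sigma_\tau$ is $\kappa$-spread for some $\kappa=\kappa(\Lambda)\in(0,\frac14)$. If also $5/\sqrt L\le\delta(\epsilon,\kappa)$, then Proposition \ref{static} gives $F(\tau)>\sqrt2-\epsilon\ge F(0)$. This contradicts the monotonicity of $F$.
\end{proof}

Theorem \ref{flat} now applies at the scale $e^{-\tau}r$. It gives $|A|(X)\le C\eta\,e^{L+1}/r$.
\end{proof}

\begin{proof}(of Corollary \ref{cor1})
Let $t\le r^2$ be a time up to which the flow is smooth. Apply Theorem \ref{main}, with $\Lambda=\sqrt2$ and scale $\sqrt t$, at each point of $M_t$. This gives $|A|^2\le C(\epsilon)/t$. The curvature blows up at the first singular time, so the flow is smooth on $[0,r^2]$. Each point moves with speed $|H|\le\sqrt n|A|$, and integrating in time gives the Hausdorff estimate.
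\end{proof}

\begin{proof}(of Corollary \ref{cor2})
Regard $M$ as a static flow. The area ratio $\vartheta(s)=\mathcal H^n(M\cap B_s(x))/\omega_ns^n$ is non-decreasing. The Gaussian density ratio at scale $r$ is the expectation of $\vartheta(r\sqrt{2Z})$, where $Z$ has the $\chi^2$ distribution with $n+2$ degrees of freedom. Letting $r\to\infty$ shows that $\vartheta\le\Lambda$. By Markov's inequality,
\begin{gather*}
\Theta\big((x,0),r\big)\le\sqrt2-\epsilon+\frac{2(n+2)\Lambda r^2}{R^2}.
\end{gather*}
Take $r^2=\epsilon R^2/(4(n+2)\Lambda)$ and apply Theorem \ref{main} with $\epsilon/2$.
\end{proof}

\end{document}
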